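\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\col}{col}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Separators and asymptotic dimension}
\author{Claude}
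\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the question of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott whether graphs of polynomial expansion have bounded asymptotic dimension. For graphs of bounded degree the answer is positive, in a sharp form: if subgraphs with $n$ vertices have balanced separators of size $o(n^{1-1/d})$, then the asymptotic dimension is at most $d$. In particular, a finitely generated group whose separation profile is $O(n^a)$ for some $a<1$ has finite asymptotic dimension. In general the answer is negative: there are locally finite graphs of infinite asymptotic dimension whose separation profile and expansion grow arbitrarily slowly.
\end{abstract}
\maketitle

\section{Introduction}\label{S.Intro}

We compare two ways of saying that a graph is easy to cut into pieces. The first is metric. A graph has \emph{asymptotic dimension} at most $d$ if, at every scale, it can be covered by $d+1$ families of uniformly bounded and well separated sets. This invariant is due to Gromov (\cite{Gromov}), and its finiteness has strong consequences in index theory (\cite{Yu}). The second is a matter of counting. The \emph{separation profile} $\sep_X(n)$ of Benjamini, Schramm and Tim\'ar (\cite{BST}) is the number of vertices one may have to delete from a subgraph of $X$ with at most $n$ vertices in order to split it into substantially smaller parts.

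A graph has \emph{strongly sublinear separators} if $\sep_X(n)=O(n^a)$ for some $a<1$. By results of Plotkin, Rao and Smith (\cite{PRS}) and of Dvo\v r\'ak and Norin (\cite{DN1}), this is equivalent to \emph{polynomial expansion}, that is, to a polynomial bound on the density $\nabla_X(r)$ of the minors of depth $r$ (see \S\ref{S.Sep} for the definitions). The first problem below was raised in \cite{Bonamy}. The second is its bounded degree case, which is the one relevant to groups.

\begin{problem}[Expansion problem]\label{Prob.General}
Does every graph, or every class of graphs, of polynomial expansion have finite asymptotic dimension?
\end{problem}

\begin{problem}[Bounded degree problem]\label{Prob.Bounded}
Let $X$ be a graph of bounded degree with $\sep_X(n)=O(n^a)$, where $a<1$. Is $\asdim X$ finite, and can it be bounded in terms of $a$?
\end{problem}

Positive answers were known for several classes with additional structure. Ostrovskii and Rosenthal showed that graphs of bounded degree which exclude a minor have finite asymptotic dimension (\cite{OR}), and the optimal bound $2$, with no assumption on the degrees, was obtained in \cite{Bonamy}. Graphs of polynomial growth were treated in \cite{Bonamy} and, with the optimal bound, by Papasoglu (\cite{Pap2}). For geometric intersection graphs see \cite{DN2,DGHM}. Under the hypotheses of Problem~\ref{Prob.Bounded} alone, the best conclusion we know of is Dvo\v r\'ak's theorem that $X$ is fractionally fragile (\cite{Dvorak}). For graphs of bounded degree this amounts to property~A, which is weaker than finite asymptotic dimension.

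We solve both problems, and the answers are opposite.

\begin{theorem}\label{T.Main}
Let $d\geq 2$ be an integer and let $X$ be a graph of bounded degree such that $\sep_X(n)=o(n^{1-1/d})$. Then $\asdim X\leq d$.
\end{theorem}

Theorem~\ref{T.Main} is sharp for every $d$. A graph of bounded degree quasi-isometric to the real hyperbolic space $\bbH^m$ has asymptotic dimension $m$, and its separation profile is of order $\log n$ if $m=2$ and of order $n^{1-1/(m-1)}$ if $m\geq 3$ (\cite{BST}; see \cite{HMT} for other hyperbolic spaces). The case $m=d$ shows that the bound is attained, and the case $m=d+1$ shows that $o$ cannot be replaced by $O$. There is no converse, since the product of two $3$-regular trees has asymptotic dimension $2$ and separation profile of order $n/\log n$ (\cite{BST}).

\begin{corollary}\label{C.Expansion}
If $X$ has bounded degree and $\nabla_X(r)=O(r^k)$ for some $k\geq0$, then $\asdim X\leq 2k+3$.
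\end{corollary}

The separation profile of a finitely generated group is that of a Cayley graph. Up to multiplicative constants it does not depend on the generating set.

\begin{corollary}\label{C.Group}
Let $\Gamma$ be a finitely generated group.
\begin{enumerate}
\item\label{1.Group} If $\sep_\Gamma(n)=O(n^a)$ with $0\leq a<1$, then $\asdim\Gamma\leq 1+\frac{1}{1-a}$.
\item\label{2.Group} If $\Gamma$ has a finite classifying space and cohomological dimension $m\geq 3$, then $\limsup_n \sep_\Gamma(n)/n^{1-1/(m-1)}>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For \eqref{1.Group}, apply Theorem~\ref{T.Main} with $d=\lfloor 1/(1-a)\rfloor+1$. In \eqref{2.Group} we have $\asdim\Gamma\geq m$ by \cite{Dranishnikov}, so the hypothesis of Theorem~\ref{T.Main} fails for $d=m-1$.
\end{proof}

Thus no closed aspherical manifold of dimension $m\geq3$ has a fundamental group whose separation profile is of smaller order than that of $\bbH^m$.

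The dimension bounds above do not involve the maximum degree, and one might expect that the assumption on the degrees can be dropped. It cannot, and Problem~\ref{Prob.General} has a negative answer.

\begin{theorem}\label{T.Example}
Let $f\colon\N\to[3,\infty)$ be nondecreasing and unbounded. There is a connected locally finite graph $X$ such that $\asdim X=\infty$, while $\sep_X(n)\leq f(n)$ and $\nabla_X(n)\leq f(n)$ for all $n$.
\end{theorem}

This is also optimal. A graph with bounded $\nabla_X$ excludes a minor, and so its asymptotic dimension is at most $2$ by \cite{Bonamy}.

The proof of Theorem~\ref{T.Main} starts from a device that Braga, Farah and Vignati used for the rigidity of uniform Roe algebras (\cite[\S4]{BFV}). They keep only the matrix coefficients of an isometry that exceed a fixed threshold. As each row has bounded mass, what is left is a graph of bounded degree, and it can be split into finitely many pieces by colouring. We apply the same threshold argument to the matrix whose $(x,y)$ entry is the probability that a random separator leaves $x$ and $y$ in one component. A greedy colouring would now use too many colours, and we replace it by Papasoglu's method of minimal separating sets (\cite{Pap1,Pap2}). The main difficulty is that the required random separators need not exist, even in a tree. Our new ingredient, Proposition~\ref{P.Height}, uses Kakutani's fixed point theorem to find a Lipschitz function on the graph such that they do exist on the preimage of every short interval.

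Terminology is fixed in \S\ref{S.Prelim}. In \S\ref{S.Even} we colour graphs which admit good random separators. In \S\ref{S.Obtain} we reduce to that case and prove Theorem~\ref{T.Main} and Corollary~\ref{C.Expansion}. Theorem~\ref{T.Example} is proved in \S\ref{S.Unbounded}, which is independent of \S\ref{S.Even} and \S\ref{S.Obtain}.

\section{Preliminaries}\label{S.Prelim}

\subsection{Graphs and asymptotic dimension}
Graphs are simple and undirected, and $\N$ contains $0$. We use the same letter for a graph and for its set of vertices. The path metric takes the value $\infty$ between different components. The \emph{components} of a set of vertices are those of the subgraph that it induces. A \emph{colouring} is an arbitrary function on the vertices, and its \emph{monochromatic components} are the components of the colour classes.

Let $A$ be a subset of a pseudometric space and let $r>0$. The \emph{$r$-components} of $A$ are the classes of the equivalence relation on $A$ generated by the pairs at distance at most $r$. Balls $B(x,t)$ are closed.

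\begin{definition}
A graph $X$ satisfies $\asdim X\leq d$ if for every $r\geq1$ it has a partition into $d+1$ sets whose $r$-components have uniformly bounded diameter in $X$. The asymptotic dimension of a class of graphs is that of their disjoint union.
\end{definition}

We write $X^r$ for the graph on $X$ in which distinct vertices are adjacent when their distance in $X$ is at most $r$. The $r$-components of a set in $X$ are its components in $X^r$.

\subsection{Separators and expansion}\label{S.Sep}
A \emph{balanced separator} of a finite graph $H$ is a set $Y\subseteq H$ such that each component of $H\setminus Y$ has at most $2|H|/3$ vertices. We let $\sep_X(n)$ be the least $k$ such that every subgraph of $X$ with at most $n$ vertices has a balanced separator with at most $k$ vertices. Using $1/2$ in place of $2/3$, as in \cite{BST}, changes this function by a factor of at most $2$.

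A finite graph $F$ is a \emph{minor of depth $r$} of $X$ if there are disjoint connected subgraphs $P_v$ of $X$, for $v\in F$, each of radius at most $r$, such that an edge of $X$ joins $P_u$ to $P_v$ whenever $u$ and $v$ are adjacent in $F$. These \emph{branch sets} can be taken finite. The \emph{expansion} $\nabla_X(r)$ is the supremum of the ratio of edges to vertices over all nonempty minors of depth $r$. The following result of \cite{PRS} is needed only for Corollary~\ref{C.Expansion}.

\begin{theorem}\label{T.PRS}
There is a constant $c$ such that, for all integers $l,t\geq1$, every graph with $n\geq2$ vertices has the complete graph $K_t$ as a minor of depth at most $cl\log n$, or has a balanced separator with at most $c(n/l+lt^2\log n)$ vertices. \qed
\end{theorem}

\subsection{Fragmentation}
We use the hypothesis of Theorem~\ref{T.Main} only through the following consequence.

\begin{definition}
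Let $\eps>0$ and let $s\geq1$ be an integer. A graph $G$ is \emph{$(\eps,s)$-fragmentable} if every finite $A\subseteq G$ has a subset $Y$ such that $|Y|\leq\eps|A|$ and all components of $A\setminus Y$ have at most $s$ vertices. We call $G$ \emph{$d$-thin} if for every $\eta>0$ there is $s$ such that $G$ is $(\eta s^{-1/d},s)$-fragmentable.
\end{definition}

The first half of the next proof is the usual recursion of Lipton and Tarjan (\cite{LT}).

\begin{lemma}\label{L.Thin}
If $X$ has bounded degree and $\sep_X(n)=o(n^{1-1/d})$, then $X^r$ is $d$-thin for every integer $r\geq1$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and choose $s$ such that $\sep_X(n)\leq\eta n^{1-1/d}$ for all $n>s$. Let $A\subseteq X$ be finite. As long as some component of what remains of $A$ has $n>s$ vertices, delete from it a balanced separator of size at most $\eta n^{1-1/d}$, and charge $\eta n^{-1/d}$ to each of its $n$ vertices. The components in which a given vertex is charged have more than $s$ vertices, and each is at most $2/3$ the size of the previous one. The total charge of a vertex is therefore at most
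\[
\eps=\eta s^{-1/d}\sum_{i\geq0}(2/3)^{i/d}.
\]
Hence $X$ is $(\eps,s)$-fragmentable.

Suppose that all balls of radius $r$ in $X$ have at most $b$ vertices. Given a finite $A\subseteq X$, let $A'$ be its $r$-neighbourhood. Choose $Y'\subseteq A'$ with $|Y'|\leq\eps b|A|$ such that the components of $A'\setminus Y'$ have at most $s$ vertices. Let $Y$ be the set of points of $A$ within distance $r$ of $Y'$, so that $|Y|\leq\eps b^2|A|$. If $x\in A\setminus Y$, then $B(x,r)\subseteq A'\setminus Y'$. Consequently each $r$-component of $A\setminus Y$ lies in a component of $A'\setminus Y'$, and $X^r$ is $(b^2\eps,s)$-fragmentable. Since $b$ does not depend on $\eta$, the lemma follows.
\end{proof}

\section{The evenly fragmentable case}\label{S.Even}

In a fragmentable graph, the deleted set is small on average. In this section we assume that it can be chosen at random so that each individual vertex is unlikely to be deleted, as in Dvo\v r\'ak's fractional fragility (\cite{Dvorak}).

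\begin{definition}
Let $p>0$ and let $s\geq1$ be an integer. A finite graph $H$ is \emph{evenly $(p,s)$-fragmentable} if there is a random set $Y\subseteq H$ such that $\bbP(v\in Y)\leq p$ for all $v\in H$, and the components of $H\setminus Y$ always have at most $s$ vertices.
\end{definition}

This property passes to induced subgraphs. The next lemma is the threshold argument mentioned in the introduction (cf.\ \cite[\S4]{BFV}).

\begin{lemma}\label{L.Threshold}
If $H$ is evenly $(p,s)$-fragmentable, then there is a pseudometric $\rho$ on $H$ such that
\begin{enumerate}
\item\label{1.Threshold} $\rho(x,y)\leq2p$ whenever $x$ and $y$ are adjacent, and
\item\label{2.Threshold} every $\rho$-ball of radius $1/2$ has at most $2s$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $H$ into the components of $H\setminus Y$ and the singletons of $Y$. Let $\kappa(x,y)$ be the probability that $x$ and $y$ belong to the same part, and put $\rho=1-\kappa$. A partition which separates $x$ from $z$ separates one of them from $y$, so $\rho$ is a pseudometric. Adjacent vertices are separated only if one of them is in $Y$, and this gives \eqref{1.Threshold}. The row sum $\sum_y\kappa(x,y)$ is the expected size of the part containing $x$, so it is at most $s$. Therefore at most $2s$ points $y$ satisfy $\kappa(x,y)\geq1/2$, which is \eqref{2.Threshold}.
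\end{proof}

The following is a finite version of the argument in \cite{Pap1,Pap2}. We include the proof because $\rho$ is not a path metric and we control its balls at only one radius.

\begin{lemma}\label{L.Minimal}
Let $(T,\rho)$ be a finite pseudometric space whose balls of radius $1/2$ have at most $N$ points. Let $\theta>0$, and let $d,m\geq1$ be integers with $m^d>N$ and $dm\theta\leq1/2$. Then $T$ has a partition into $d$ sets whose $\theta$-components have at most $N$ points.
\end{lemma}

\begin{proof}
Put $Y_0=T$. Given $Y_i$, let $Y_{i+1}\subseteq Y_i$ be a set of least cardinality such that the $\theta$-components of $Y_i\setminus Y_{i+1}$ have at most $N$ points. It suffices to prove that $Y_d=\emptyset$, since the sets $Y_i\setminus Y_{i+1}$, for $i<d$, are then as required.

Fix $x\in T$ and write $B_t=B(x,t)$. For $0\leq t\leq1/2$, let
\[
Y'=(Y_{i+1}\setminus B_t)\cup\big(Y_i\cap(B_{t+\theta}\setminus B_t)\big).
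\]
The set $Y_i\setminus Y'$ is the union of $Y_i\cap B_t$ and $(Y_i\setminus Y_{i+1})\setminus B_{t+\theta}$. These two sets are more than $\theta$ apart, and the first has at most $N$ points. So all $\theta$-components of $Y_i\setminus Y'$ have at most $N$ points. By minimality $|Y_{i+1}|\leq|Y'|$, and hence
\[
|Y_{i+1}\cap B_t|\leq|Y_i\cap(B_{t+\theta}\setminus B_t)|.
\]
If $t+m\theta\leq1/2$, we add these inequalities for the radii $t,t+\theta,\dots,t+(m-1)\theta$ and obtain
\[
m\,|Y_{i+1}\cap B_t|\leq|Y_i\cap B_{t+m\theta}|.
\]
Applying this $d$ times gives $m^d|Y_d\cap B_0|\leq|B_{dm\theta}|\leq N<m^d$. Thus $x\notin Y_d$.
\end{proof}

\begin{proposition}\label{P.Even}
Let $d,r\geq1$ be integers and let $H$ be evenly $(p,s)$-fragmentable, where $12drps^{1/d}\leq1$. Then $H$ has a partition into $d$ sets whose $r$-components, for the path metric of $H$, have at most $2s$ vertices.
\end{proposition}

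\begin{proof}
Let $\rho$ be given by Lemma~\ref{L.Threshold}. Put $N=2s$, $\theta=2rp$ and $m=\lfloor(2s)^{1/d}\rfloor+1$. Then $m^d>N$ and $m\leq3s^{1/d}$, so $dm\theta\leq1/2$ and Lemma~\ref{L.Minimal} applies. Vertices at distance at most $r$ in $H$ are at $\rho$-distance at most $\theta$, so every $r$-component lies in a $\theta$-component.
\end{proof}

\begin{remark}\label{R.Tree}
Proposition~\ref{P.Even} needs $s$ to be polynomial in $1/p$, and small separators do not provide this. Suppose that a complete binary tree of large depth is evenly $(p,s)$-fragmentable, with $p\leq 1/2$. Each vertex at depth $i=\lfloor1/(2p)\rfloor-1$ stays connected to the root with probability at least $1/2$, and so $s\geq2^{i-1}$.
\end{remark}

\section{Obtaining even fragmentation}\label{S.Obtain}

The obstruction in Remark~\ref{R.Tree} disappears if we restrict to boundedly many consecutive levels of the tree. We now show that every fragmentable graph of bounded degree has a system of levels with the same effect. Passing from groups of levels to the whole graph will cost one colour.

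\subsection{A height function}
A \emph{height function} on a graph $G$ is a map $\ell\colon G\to\Z$ such that $|\ell(u)-\ell(v)|\leq1$ whenever $u$ and $v$ are adjacent. An \emph{$h$-slab} of $\ell$ is the subgraph induced by the preimage of $h$ consecutive integers.

We recall Kakutani's theorem (\cite{Kakutani}). Let $\cW$ be a nonempty compact convex subset of a Euclidean space, and let $\Phi$ assign a nonempty convex subset of $\cW$ to each point of $\cW$. If the graph of $\Phi$ is closed, then $w\in\Phi(w)$ for some $w\in\cW$.

\begin{proposition}\label{P.Height}
Let $D,h\geq1$ be integers and put $C=16(4D)^{h+1}$. Let $G$ be a finite graph of maximum degree at most $D$ which is $(\eps_i,s_i)$-fragmentable for $i=1,2$. Then $G$ has a height function all of whose $h$-slabs are evenly $(C\eps_i,s_i)$-fragmentable for $i=1,2$.
\end{proposition}

The height will be the logarithm of a weight. Given a weight, we fragment each set of vertices of comparable weight and pass some of its total weight to the deleted vertices. At a fixed point of this procedure no vertex of the set can be deleted often, since it would then be too heavy to belong to the set.

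\begin{proof}
Put $\lambda=4D$ and
\[
\cW=\Big\{w\colon G\to[1,\infty)\;\Big|\;\sum_vw(v)\leq2|G|\Big\}.
\]
This set is nonempty, compact and convex. For $w\in\cW$ and $j\in\Z$, let
\[
T_j(w)=\{v\mid\lambda^{j-1}<w(v)<\lambda^{j+h}\}\quad\text{and}\quad T_j^+(w)=\{v\mid w(v)\geq\lambda^{j-1}\}.
\]
Let $J$ be the finite set of those $j$ for which $T_j(w)\neq\emptyset$ for some $w\in\cW$. Summing a geometric series at each vertex gives
\begin{equation}\label{Eq.Mass}
\sum_{j\in J}\lambda^{j-1}|T_j^+(w)|\leq2\sum_vw(v).
\end{equation}

For $i\in\{1,2\}$ and $j\in J$, let $\cY_{ij}(w)$ be the family of all $Y\subseteq G$ such that $|Y|\leq\eps_i|T_j^+(w)|$ and the components of $T_j(w)\setminus Y$ have at most $s_i$ vertices. It is nonempty, because $G$ is $(\eps_i,s_i)$-fragmentable and $T_j(w)\subseteq T_j^+(w)$. Let $\Phi(w)$ be the set of all functions of the form
\begin{equation}\label{Eq.Phi}
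v\longmapsto1+\frac1\lambda\sum_{u\text{ adjacent to }v}w(u)+\sum_{i=1}^2\sum_{j\in J}\frac{\lambda^{j-1}}{16\eps_i}\,p_{ij}(v),
\end{equation}
where each $p_{ij}$ is a convex combination of characteristic functions of members of $\cY_{ij}(w)$. Then $\Phi(w)$ is nonempty, compact and convex. By \eqref{Eq.Mass}, the sum of the values of the function \eqref{Eq.Phi} is at most
\[
|G|+\frac14\sum_vw(v)+\frac{2}{16}\sum_{j\in J}\lambda^{j-1}|T_j^+(w)|\leq|G|+\frac12\sum_vw(v)\leq2|G|.
\]
Hence $\Phi(w)\subseteq\cW$.

We check that the graph of $\Phi$ is closed. If $w'$ is close enough to $w$, then $T_j(w)\subseteq T_j(w')$ and $T_j^+(w')\subseteq T_j^+(w)$ for all $j\in J$. Therefore $\cY_{ij}(w')\subseteq\cY_{ij}(w)$, and every $p_{ij}$ allowed for $w'$ is allowed for $w$. The remaining terms of \eqref{Eq.Phi} are continuous in $w$. So if $w_n\to w$, then every limit of elements of $\Phi(w_n)$ belongs to $\Phi(w)$.

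By Kakutani's theorem, some $w\in\cW$ equals the function \eqref{Eq.Phi} for a suitable choice of the $p_{ij}$. All terms of \eqref{Eq.Phi} are nonnegative, so each is at most $w(v)$. In particular $w(u)\leq\lambda w(v)$ for adjacent $u$ and $v$, and
\[
\ell(v)=\lfloor\log_\lambda w(v)\rfloor
\]
is a height function. For the same reason, every $v\in T_j(w)$ satisfies
\[
p_{ij}(v)\leq16\eps_i\lambda^{1-j}w(v)\leq16\lambda^{h+1}\eps_i=C\eps_i.
\]
The convex combination $p_{ij}$ describes a random $Y\in\cY_{ij}(w)$ with $\bbP(v\in Y)=p_{ij}(v)$. Thus $T_j(w)$ is evenly $(C\eps_i,s_i)$-fragmentable. Finally, the slab $\ell^{-1}(\{j,\dots,j+h-1\})$ is contained in $T_j(w)$, and it is empty if $j\notin J$.
\end{proof}

\subsection{Gluing the slabs}
The gluing follows the proof of the Hurewicz theorem for asymptotic dimension by Kolmogorov's trick (see \cite{BDLM}). It uses two scales, which is why Proposition~\ref{P.Height} has two pairs of parameters.

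\begin{theorem}\label{T.Colour}
Every $d$-thin graph of bounded degree has a colouring with $d+1$ colours whose monochromatic components have uniformly bounded cardinality.
\end{theorem}

\begin{proof}
Let $D\geq1$ bound the degrees, and put $h=3(d+1)$ and $C=16(4D)^{h+1}$. By $d$-thinness, the graph is $(\eps_1,s_1)$-fragmentable for some pair with
\begin{equation}\label{Eq.First}
36dC\eps_1s_1^{1/d}\leq1.
\end{equation}
Put $S=2s_1(D+1)$. The graph is also $(\eps_2,s_2)$-fragmentable for some pair with
\begin{equation}\label{Eq.Second}
12d(S+1)C\eps_2s_2^{1/d}\leq1.
\end{equation}
Let $S'=2s_2(1+DS)$. We will colour an arbitrary finite induced subgraph $G$ with the colours $0,\dots,d$ so that no connected set of $S'+1$ vertices is monochromatic. Since $S'$ does not depend on $G$, compactness of the space of all colourings then gives the theorem.

Let $\ell$ be the height function on $G$ given by Proposition~\ref{P.Height}. For $q\in\Z$, let $L_q$ be the subgraph induced by
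\[
\{v\in G\mid q(d+1)\leq\ell(v)\leq q(d+1)+d\}.
\]
We call $L_q$ an even or an odd \emph{layer} according to the parity of $q$.

\begin{claim}\label{Cl.Layer}
Each layer $L_q$ has a colouring by $0,\dots,d$ whose monochromatic components have at most $S$ vertices, and in which, for each $k$, no vertex of height $q(d+1)+k$ has colour $k$.
\end{claim}

\begin{proof}
We work inside the graph $L_q$. By \eqref{Eq.First} and Proposition~\ref{P.Even}, it has a partition $Z_1,\dots,Z_d$ into sets whose $3$-components have at most $2s_1$ vertices. For $1\leq k\leq d$, let $U_k$ consist of $Z_k$ and its neighbours. Let $U_0$ be the set of those $v$ all of whose neighbours belong to the same part as $v$.

Every vertex belongs to at least two of the sets $U_0,\dots,U_d$. Indeed, a vertex of $Z_k$ is in $U_k$, and it is either in $U_0$ or adjacent to another part. Each component of $U_0$ is a connected subset of a single $Z_k$, so it has at most $2s_1$ vertices. For $k\geq1$, send each vertex of $U_k$ to an equal or adjacent vertex of $Z_k$. This map is at most $(D+1)$-to-one, and it sends each component of $U_k$ into a $3$-component of $Z_k$. So the components of $U_k$ have at most $S$ vertices.

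Now give a vertex $v$ of height $q(d+1)+t$ any colour $k\neq t$ such that $v\in U_k$.
\end{proof}

Colour the even layers as in Claim~\ref{Cl.Layer}. For odd $q$, consider the $h$-slab $T_q$ induced by $L_{q-1}\cup L_q\cup L_{q+1}$. By \eqref{Eq.Second} and Proposition~\ref{P.Even}, it has a colouring by $1,\dots,d$ such that the $(S+1)$-components of the colour classes, for the path metric of $T_q$, have at most $2s_2$ vertices. We use the restriction of this colouring on $L_q$.

Let $K$ be a monochromatic component of $G$, of colour $k$. The set $\ell(K)$ is an interval of integers, and it omits $q(d+1)+k$ for every even $q$. Hence $K$ meets at most one odd layer. If it meets none, then it lies in one even layer and $|K|\leq S$.

Suppose that $K$ meets the odd layer $L_q$. Then $K\subseteq T_q$, and the components of $K\setminus L_q$ have at most $S$ vertices. Along a simple path in $K$, consecutive visits to $L_q$ are therefore at most $S+1$ steps apart. So $K\cap L_q$ lies in one $(S+1)$-component of a colour class of the colouring chosen for $T_q$, and $|K\cap L_q|\leq2s_2$. Every component of $K\setminus L_q$ is adjacent to $K\cap L_q$, and we conclude that $|K|\leq2s_2(1+DS)=S'$.
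\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Main}]
Fix an integer $r\geq1$. The graph $X^r$ has bounded degree, and it is $d$-thin by Lemma~\ref{L.Thin}. Theorem~\ref{T.Colour} gives $S'$ and a partition of $X$ into $d+1$ sets whose $r$-components have at most $S'$ vertices. These have diameter at most $rS'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.Expansion}]
Consider a subgraph of $X$ with $n\geq2$ vertices and let $l=\lceil n^{1/(2k+2)}\rceil$. The ratio of edges to vertices in $K_t$ is $(t-1)/2$. So, with $c$ as in Theorem~\ref{T.PRS}, there is $t=O((l\log n)^k)$ such that $K_t$ is not a minor of $X$ of depth at most $cl\log n$. That theorem gives
\[
\sep_X(n)=O\big(n^{1-1/(2k+2)}(\log n)^{2k+1}\big).
\]
Theorem~\ref{T.Main} now applies with $d=\lfloor2k\rfloor+3>2k+2$.
\end{proof}

\begin{remark}
Metrizability plays no role here. Let $(X,\mathcal E)$ be a uniformly locally finite coarse space, as in \cite{BFV}. Every symmetric entourage $E$ containing the diagonal defines a graph of bounded degree, and a connected set with at most $S'$ vertices in this graph is bounded by the $S'$-fold composition of $E$. If all these graphs are $d$-thin, then Theorem~\ref{T.Colour} shows that $(X,\mathcal E)$ has asymptotic dimension at most $d$. For metric spaces of bounded geometry, this is equivalent to the diagonal dimension of $\ell_\infty(X)\subseteq\mathrm C^*_u(X)$ being at most $d$ (\cite{LLW}).
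\end{remark}

\section{Graphs of unbounded degree}\label{S.Unbounded}

The graph in Theorem~\ref{T.Example} is built from tilings of cubes by boxes of very different proportions. Its dimension is large for topological reasons, and its sparsity is witnessed by an ordering of the boxes.

\subsection{Ordered graphs}
Let $G$ be a graph with a linear order on its vertices. We say that $u$ is \emph{$r$-reachable} from $v$ if $u\leq v$ and there is a path of length at most $r$ from $v$ to $u$ all of whose inner vertices are greater than $v$. In particular, $v$ is reachable from itself. Let $\col_r(G)$ be the supremum, over $v$, of the number of vertices that are $r$-reachable from $v$. These are the strong colouring numbers of Kierstead and Yang (\cite{KY}), taken with respect to one fixed order. The following lemma is standard (cf.\ \cite{Zhu}).

\begin{lemma}\label{L.Col}
Every ordered graph $G$ satisfies $\sep_G(n)\leq\col_n(G)$ and $\nabla_G(n)\leq\col_{4n+1}(G)$ for all $n$.
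\end{lemma}

\begin{proof}
Let $H$ be a subgraph with at most $n$ vertices. For $v\in H$, let $K_v$ be the component of $v$ in the subgraph of $H$ induced by $\{u\mid u\geq v\}$. If no $K_v$ has more than $2|H|/3$ vertices, then the empty set is a balanced separator. Otherwise, take the greatest $v$ with $|K_v|>2|H|/3$. Let $Y$ consist of $v$ and of the neighbours of $K_v$ in $H\setminus K_v$. All of these are $n$-reachable from $v$. A component of $H\setminus Y$ is either disjoint from $K_v$ or equal to $K_u$ for some $u>v$. So $Y$ is a balanced separator.

Next, consider a nonempty minor of depth $n$ with finite branch sets. Choose the branch set $P$ whose least vertex $v$ is greatest. If $Q$ is an adjacent branch set, then a path of length at most $4n+1$ inside $P\cup Q$ leads from $v$ to the least vertex of $Q$. Its first vertex below $v$ lies in $Q$ and is $(4n+1)$-reachable from $v$. Hence every such minor has a vertex of degree at most $\col_{4n+1}(G)$. Deleting such vertices one at a time gives the second inequality.
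\end{proof}

\subsection{Adding a dimension}
Let $B$ be a finite ordered graph with vertices $b_1<\dots<b_N$, and let $M\geq3$ be an integer. We define an ordered graph $B[M]$. Its vertices are the pairs $(b_i,I)$, where $I$ is one of the intervals
\[
[kM^{-i},(k+1)M^{-i}],\qquad k=0,\dots,M^i-1.
\]
We call $i$ the \emph{level} of such a vertex. Distinct vertices $(b,I)$ and $(b',I')$ are adjacent if $b$ and $b'$ are equal or adjacent and $I\cap I'\neq\emptyset$. The \emph{key} of $(b,I)$ is $\min I-2|I|$, where $|I|$ is the length of $I$. We order $B[M]$ by increasing key, breaking ties arbitrarily.

\begin{lemma}\label{L.Step}For every $r\in\N$ the following holds.
\begin{enumerate}
\item\label{1.Step} $\col_r(B[M])\leq4|B|$.
\item\label{2.Step} If $r<M$, then $\col_r(B[M])\leq2\col_r(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $v=(b_i,[a,a+\delta])$, where $\delta=M^{-i}$. Its key is $a-2\delta$. Let $u=(b_j,I)$ be $r$-reachable from $v$ along the path $v=v_0,\dots,v_m=u$.

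\eqref{1.Step} The interval $I$ meets the interval of a vertex $v'\geq v$, namely $v_{m-1}$, or $v$ itself if $m=0$. Hence $\max I$ is at least the key of $v'$, and so at least $a-2\delta$. Together with $u\leq v$ this gives
\[
\min I-2|I|\leq a-2\delta\leq\min I+|I|.
\]
At most four intervals of each level satisfy these inequalities.

\eqref{2.Step} Let $J=(a-\delta,a+r\delta]$. We first compare $v$ with the vertices whose intervals meet $J$. Such a vertex of level less than $i$ has key at most $a+r\delta-2M\delta<a-2\delta$, so it is less than $v$. Such a vertex of level greater than $i$ has key greater than $a-\delta-3\delta/M\geq a-2\delta$, so it is greater than $v$.

We show by induction that, for $p<m$, the vertex $v_p$ has level at least $i$ and its interval is contained in
\[
[a-p\delta/M,\ a+(p+1)\delta]\subseteq J.
\]
This is clear for $p=0$. If $0<p<m$, then the interval of $v_p$ meets that of $v_{p-1}$, and hence meets $J$. Since $v_p>v$, its level is at least $i$, which gives the bound on the right endpoint. If the level is $i$, then the left endpoint is at least $a$, again because $v_p>v$. Otherwise the interval has length at most $\delta/M$. The bound on the left endpoint follows in both cases.

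Thus $I$ meets $J$, and $u\leq v$ forces $j\leq i$. The first coordinates of $v_0,\dots,v_m$ form a walk in $B$, with repetitions allowed, in which only the last term can be less than $b_i$. Hence $b_j$ is $r$-reachable from $b_i$.

It remains to see that each $j$ allows at most two intervals $I$. If $j<i$, this holds because $J$ is half-open and has length $(r+1)\delta\leq M^{-j}$. If $j=i$, then $u\leq v$ and $I\cap J\neq\emptyset$ leave only $[a-\delta,a]$ and $[a,a+\delta]$.
\end{proof}

The lower bound on the dimension comes from Gale's Hex theorem (\cite{Gale}). It states that every colouring of $\{1,\dots,K\}^d$ with $d$ colours contains a monochromatic sequence which joins two opposite faces and whose consecutive terms differ by at most $1$ in each coordinate.

\begin{lemma}\label{L.Cube}
Let $\varphi\colon\N\to[1,\infty)$ be nondecreasing and unbounded. For all integers $d\geq1$ and $M\geq3$ there is a finite connected ordered graph $G_{d,M}$ such that
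\begin{enumerate}
\item\label{1.Cube} $\col_r(G_{d,M})\leq2^d\varphi(r)$ for all $r$, and
\item\label{2.Cube} every colouring of $G_{d,M}$ with $d$ colours has a monochromatic component containing two vertices at distance at least $M-1$ in $G_{d,M}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_0$ be a single vertex. Given $B_i$, choose an integer $M_i\geq M$ with $\varphi(M_i)\geq4|B_i|$ and put $B_{i+1}=B_i[M_i]$. Let $G_{d,M}=B_d$.

We have $\col_r(B_i)\leq2^i\varphi(r)$ by induction on $i$. The inductive step is Lemma~\ref{L.Step}\eqref{2.Step} if $r<M_i$, and Lemma~\ref{L.Step}\eqref{1.Step} if $r\geq M_i$. This proves \eqref{1.Cube}.

Identify a vertex $(b,I)$ of $B_{i+1}$ with $b\times I$, recursively. The vertices of $B_d$ then become closed boxes which tile $[0,1]^d$, and two of them are adjacent exactly when they intersect. In particular $B_d$ is connected. The boxes have rational corners, so each is a union of cubes of one regular grid. Given a colouring of the boxes with $d$ colours, give each grid cube the colour of its box. By the Hex theorem, some monochromatic component of $B_d$ contains two boxes which touch opposite faces of $[0,1]^d$. All sides of all boxes have length at most $1/M$. Hence every path in $B_d$ between these two boxes has at least $M$ vertices.
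\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Example}]
Put $g(r)=f(\lfloor r/4\rfloor)$ and apply Lemma~\ref{L.Cube} with $\varphi=\sqrt g$. For each $d$, choose an integer $r_d\geq1$ with $\varphi(r_d)\geq2^d$. Let $H_{d,M}$ be obtained from $G_{d,M}$ by replacing each edge with a path of length $r_d$. Order it by listing the old vertices first, in their order, and then the new vertices of each path from one end to the other.

At most three vertices are reachable from a new vertex: itself, its predecessor on its path, and the far end of the path. From an old vertex, no other vertex is $r$-reachable if $r<r_d$. If $r\geq r_d$, then at most $2^d\varphi(r)\leq g(r)$ vertices are. Since $g\geq3$, we get $\col_r(H_{d,M})\leq g(r)$ for all $r$, $d$ and $M$.

Enumerate the graphs $H_{d,M}$ as $F_1,F_2,\dots$, and let $o_q$ be the least vertex of $F_q$. Let $X$ be their disjoint union together with the edges $o_qo_{q+1}$, ordered so that $F_q$ precedes $F_{q+1}$. Then $X$ is connected and locally finite, and each $F_q$ is isometrically embedded in it. A path witnessing reachability from a vertex of $F_q\setminus\{o_q\}$ cannot have $o_q$ as an inner vertex, so it stays in $F_q$. Only $o_q$ and $o_{q-1}$ can be reachable from $o_q$. Hence $\col_r(X)\leq g(r)$ for all $r$, and Lemma~\ref{L.Col} gives
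\[
\sep_X(n)\leq g(n)\leq f(n)\quad\text{and}\quad\nabla_X(n)\leq g(4n+1)=f(n).
\]

Finally, fix $d$ and a partition of $X$ into $d$ sets. For every $M$, the partition colours the old vertices of $H_{d,M}$. By Lemma~\ref{L.Cube}\eqref{2.Cube}, one of the $d$ sets has an $r_d$-component of diameter at least $r_d(M-1)$. As $r_d$ does not depend on $M$, it follows that $\asdim X\geq d$. This holds for all $d$, so $\asdim X=\infty$.
\end{proof}

\end{document}
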